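\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathbf p}
\newcommand{\ii}{\mathbf i}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title[Modular character theory]{Modular character theory for infinite-dimensional general linear, symplectic and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The large-rank limits of normalized irreducible characters of the classical groups are known over $\C$, and so are their $q$-analogues for $0<q<1$. We study these limits for the classical algebraic groups in characteristic $p$, where Weyl's formula fails. For every prime $p$ and all four classical series we find the complete list of extreme limits. They are products of Frobenius-twisted exponentials and of polynomials obtained by evaluating the weights of simple $SL(2)$-modules at roots of unity. In the symplectic and orthogonal cases a parity rule appears. The main tool is restriction to wreath products.
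\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}
The character theory of infinite-dimensional classical groups starts from a limit problem: which functions arise from normalized irreducible characters as the rank grows? For unitary groups the answer is Voiculescu's list \cite{Vo,VK}, whose completeness is equivalent to Edrei's theorem on doubly infinite totally positive sequences \cite{E}. Boyer \cite{Bo} treated the orthogonal and symplectic groups; see also \cite{OO1,OO2}. Gorin \cite{G} solved a $q$-deformed problem in type $A$ for $0<q<1$. Cuenca and Gorin \cite{CG} extended this to the other three series, and Sato \cite{Sa} interpreted their result through quantum groups. In all these settings the characters in finite rank are given by Weyl's formula.

That formula is lost in characteristic $p$. When $p$ is fixed and the rank is large, no closed formula is known even for the dimensions of the simple modules. Work on this regime has concentrated on Zalesskii's inductive systems, which record the simple modules that can occur in a limit, but not their proportions. Classifications were obtained for fundamental modules of symplectic groups \cite{BS} and for bounded weight multiplicities \cite{BOS}. For symmetric groups, minimal inductive systems were classified in \cite{BK,Co3}, and Coulembier \cite{Co2,Co3} related inductive systems, partly conjecturally, to the higher Verlinde categories of \cite{BEO,Co1}.

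Here we show that the limit problem has an explicit answer in every characteristic, although the characters whose limits are taken do not.

\subsection{Modular characters: main results}
Fix a prime $p$ and let $\Bbbk=\overline{\mathbb F}_p$. For $G=A,B,C,D$, let $G(N)$ be the algebraic group $GL(N)$, $Spin(2N+1)$, $Sp(2N)$, $Spin(2N)$ over $\Bbbk$. Let $\chi_\lambda$ be the formal character of its simple module $L(\lambda)$. This is a Laurent polynomial in $x_1,\dots,x_N$ (in their square roots for spin groups), which we view as a function on the compact torus. We study the limits
\begin{equation}\label{limit}
\lim_{N\to\infty}\frac{\chi_{\lambda(N)}(x_1,\dots,x_k,1^{N-k})}{\chi_{\lambda(N)}(1^N)},\qquad k=1,2,\dots,
\end{equation}
the convergence being uniform for each $k$.

Call a function on the torus of $G(N)$ \emph{positive} if it equals $\sum c_\lambda\chi_\lambda$ with $c_\lambda\ge0$ and $\sum c_\lambda\dim L(\lambda)<\infty$. A \emph{character of $G(\infty)$} is a sequence of positive functions $f_N$ with $f_N(1^N)=1$ and $f_{N+1}(x,1)=f_N(x)$. Every limit \eqref{limit} is a character. Every character is a unique mixture of extreme characters, and every extreme character is a limit \eqref{limit}; see Proposition \ref{mult}.

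Let $\Theta=\Z[1/p]\cap[0,1)$. For $\theta=\sum_{s\ge1}d_sp^{-s}\in\Theta$, with digits $0\le d_s<p$, define a finite multiset and a real palindromic polynomial by
\[
B_\theta=\Big\{\exp\Big(\pi\ii\sum_s\frac{d_s-2j_s}{p^s}\Big):0\le j_s\le d_s\Big\},\qquad
\Pi_\theta(x)=\prod_{\beta\in B_\theta}(1+\beta x).
\]
If $\theta=n/p^m$, then $B_\theta$ consists of the numbers $q^j$, where $q=e^{\pi\ii/p^m}$ and $j$ runs over the weights of the simple $SL(2)$-module $L(n)$. For example,
\[
\Pi_0=1+x,\qquad \Pi_{(p-2)/p}=1+x+\dots+x^{p-1},\qquad \Pi_{1/p^m}=1+2x\cos(\pi/p^m)+x^2 .
\]

\begin{thm}\label{thmA}
The extreme characters of $GL(\infty)$ are exactly the products $\prod_i\phi(x_i)$ with
\begin{equation}\label{formA}
\phi(x)=x^m\prod_{s\ge0}e^{\gamma_s^+(x^{p^s}-1)+\gamma_s^-(x^{-p^s}-1)}
\prod_i\frac{\Pi_{\theta_i^+}(b_i^+x)}{\Pi_{\theta_i^+}(b_i^+)}
\prod_i\frac{\Pi_{\theta_i^-}(b_i^-x^{-1})}{\Pi_{\theta_i^-}(b_i^-)} .
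\end{equation}
Here $m\in\Z$, the numbers $\gamma_s^\pm\ge0$ are summable, $\theta_i^\pm\in\Theta$, $0<b_i^+\le1$, $0<b_i^-<1$, and the finite or countable products $\prod_i\Pi_{\theta_i^\pm}(b_i^\pm)$ converge. The parameters are unique up to the order of the factors.
\end{thm}

For a palindromic polynomial $P$ put $\widehat P(x)=x^{-\deg P/2}P(x)/P(1)$. Say that $\theta$ is \emph{allowed} in a given type if it satisfies the following condition.
\[
\begin{array}{c|cc}
 & \text{type }C & \text{types }B,\ D\\ \hline
p\text{ odd} & \sum_s d_s\text{ is odd} & \sum_s d_s\text{ is even}\\
p=2 & \theta\ne0 & \text{no condition}
\end{array}
\]

\begin{thm}\label{thmBCD}
In types $B,C,D$, the extreme characters of $G(\infty)$ are exactly the products $\prod_i\phi(x_i)$ with
\begin{equation}\label{formBCD}
\phi(x)=\psi(x)\psi(x^{-1})\prod_{\theta\in S}\widehat\Pi_\theta(x).
\end{equation}
Here $\psi$ is a function \eqref{formA} with $m=0$ and no minus parameters, and $S$ is a finite set of allowed indices. The pair $(\psi,S)$ is unique.
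\end{thm}

\subsection{Further remarks and outlook}
Call $\theta$ \emph{restricted} if $\theta<1-1/p$. The other indices give Frobenius twists, because
\begin{equation}\label{twist}
\Pi_{(p-1+\theta)/p}(x)=\Pi_\theta(x^p).
\end{equation}
The restricted indices also label the simple objects of the category $\mathrm{Ver}_{p^\infty}$ of \cite{BEO,Co1}, and $\Pi_\theta'(0)$ is the Frobenius--Perron dimension. These objects thus take over the role that the even and odd lines play in characteristic zero. Voiculescu's factor $(1-\alpha x)^{-1}$ survives as the infinite product $\prod_s\Pi_{(p-2)/p}((\alpha x)^{p^s})$.

Unlike in characteristic zero, an extreme character need not be analytic near the torus, as $\prod_{s\ge2}(1+s^{-2}x^{p^s})$ shows. Unlike in \cite{CG}, types $B$ and $D$ have the same characters. This follows at once from $Spin(2N)\subset Spin(2N+1)\subset Spin(2N+2)$, so type $B$ will not be mentioned again.

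Two questions are left open. We do not describe the sequences $\lambda(N)$ for which \eqref{limit} exists, and in particular we do not decide whether every limit is extreme. We also do not treat complex quantum groups at roots of unity, where our wreath product argument is unavailable.

\subsection{Methodology}
Section \ref{sec:constr} constructs the characters from tilting modules. Section \ref{sec:one} proves an auxiliary result about power series, a modular form of Thoma's theorem \cite{Th} whose shape is suggested by \cite{Co2,Co3}. We include its proof for lack of a published one. Its main input is Turner's formula for RoCK blocks \cite{T}.

The central difficulty is to pass from power series to two-sided series, and then to the other types. In characteristic zero the coefficients $c_\lambda$ are Toeplitz minors. Here they are infinite sums of minors weighted by unknown decomposition numbers. Instead of estimating them, we restrict from $G(Nn)$ to $G(N)\wr S_n$. This shows that each coefficient of $\prod_{x^k=z}\phi(x)$, as a function of $k$, is a multiplicative Brauer character of the symmetric groups. The asymptotics as $k\to\infty$ then separate the factors of $\phi$ (Section \ref{sec:A}). The parity rule is proved in Section \ref{sec:BCD} by Howe duality.

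\subsection{Terminology and conventions}
We write $\T$ for the unit circle, $\ii=\sqrt{-1}$, $\zeta=e^{\pi\ii/p}$, and $\K$ for the set of positive integers prime to $p$. A \emph{fibre} is the set of solutions of $x^p=z$ for some $z\ne0$. Its points $x_1,\dots,x_p$ are always numbered so that $|\arg x_1|\le\dots\le|\arg x_p|$.

For $\phi,\phi'\in1+x\R[[x]]$, the notation $\phi\sim\phi'$ means $\phi/\phi'\in\R[[x^p]]$. For a multiset $B$ put $\phi\otimes B=\prod_{\beta\in B}\phi(\beta x)$. A polynomial $P$ with $P(0)=1$ factors as $P_0(x)P_1(x^p)$ with $P_1(0)=1$ and $\deg P_1$ maximal. We call $P_0$ its \emph{restricted part} and $P_1$ its \emph{twisted part}. Equivalent polynomials have equal restricted parts.

\section{Characters of $GL(N)$, $Sp(2N)$ and $Spin(2N)$}

\subsection{Simple and tilting modules}
Our reference for standard facts is \cite{J}. Let $r$ be a power of $p$. A dominant weight is \emph{$r$-restricted} if its coordinates in the fundamental weights lie in $[0,r)$. For $GL(N)$ we include $\det$ among these weights, so that $r$-restricted weights are partitions. Restricted means $p$-restricted.

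Steinberg's tensor product theorem says that $\chi_{\lambda+r\mu}(x)=\chi_\lambda(x)\chi_\mu(x^r)$ for $r$-restricted $\lambda$. Thus an invariant Laurent polynomial on the torus has a unique expansion
\begin{equation}\label{steinberg}
f(x)=\sum_{\lambda\ r\text{-restricted}}\chi_\lambda(x)\,Q_\lambda(x^r)
\end{equation}
with invariant $Q_\lambda$, and $f$ is positive if and only if all $Q_\lambda$ are.

\begin{lem}\label{stblock}
Let $f$ be positive for $GL(N)$ and let $n_1<\dots<n_N$ be integers. In $\det[x_i^{n_j}]f$ keep the monomials whose exponents are all divisible by $r$, put $z_i=x_i^r$, and divide by $\det[z_i^{j-1}]$. The result is positive.
\end{lem}
\begin{proof}
Put $a=\det[x_i^{j-1}]$ and $\delta=(N-1,\dots,0)$. Since $\det[x_i^{n_j}]/a$ is the character of a module, it suffices to consider $a\chi_\lambda$. The weights with $\lambda+\delta\in r\Z^N$ form a union of blocks \cite[II.7.2]{J}. For other $\lambda$ nothing is kept. If $\lambda+\delta=r(\mu+\delta)$, then $a\chi_\lambda=(a\chi_\mu)(x^r)$.
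\end{proof}

We also use Smith's theorem \cite[II.5.21]{J}: if $\lambda-\nu$ lies in the root lattice of a standard Levi subgroup, then $\dim L(\lambda)_\nu$ can be computed in that subgroup.

\begin{prop}[Howe duality; \cite{D,AR}, see also \cite{BT}]\label{howe}
Let $X$ be a vector space if $G=A$, a symplectic space if $G=C$, and an orthogonal space with $p$ odd if $G=D$. Then $G(N)$ acts on $\bigwedge(\Bbbk^N\otimes X)$, commuting with $GL(X)$, $Sp(X)$ or $O(X)$ respectively. Its weight spaces are $\bigwedge^{j_1}X\otimes\dots\otimes\bigwedge^{j_N}X$, of weight $(j_i-\epsilon)_i$, where $\epsilon=0$ in type $A$ and $\epsilon=\frac12\dim X$ otherwise. For odd $p$, the group $G(N)$ generates the whole commutant.
\end{prop}

In the algebra generated by $G(N)$, take a primitive idempotent belonging to $L(\lambda)$ and let $M_\lambda(X)$ be its image (zero if there is none). The weight space of weight $\nu$ is the direct sum of the $M_\lambda(X)$ with multiplicities $\dim L(\lambda)_\nu$. Let $d$ be an additive and multiplicative function on the modules of a group acting on $X$ and preserving its form. Then
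\begin{equation}\label{howeid}
\prod_{i=1}^N\Big(\sum_j d(\textstyle\bigwedge^jX)\,x_i^{j-\epsilon}\Big)=\displaystyle\sum_\lambda d(M_\lambda(X))\,\chi_\lambda .
\end{equation}

\subsection{Symmetric functions}
A series $\phi=\sum h_nx^n\in1+x\R[[x]]$ defines a specialization of symmetric functions. We write $\pp_k$ for the power sums. Put $I_\mu=\sum_\lambda[\Delta(\lambda):L(\mu)]s_\lambda$, where $\Delta(\lambda)$ is the Weyl module. The Cauchy identity gives $\prod_i\phi(x_i)=\sum_\mu I_\mu(\phi)\chi_\mu$. Call $\phi$ \emph{$p$-positive} if all $I_\mu(\phi)\ge0$, and \emph{weakly $p$-positive} if this holds for restricted $\mu$.

By \eqref{steinberg}, the $\chi_\mu$ that are not $r$-restricted span the ideal generated by the $\pp_{rk}$. Dually,
\begin{equation}\label{span}
\operatorname{span}\{I_\mu:\mu\text{ is $r$-restricted}\}=\R[\pp_k:r\nmid k].
\end{equation}
The restricted $I_\mu$ are the indecomposable projective characters of the symmetric groups \cite{Gr}. The cone $\mathcal K$ that they span is closed under products, skewing by Schur functions and projections to blocks. It contains $s_\kappa$ for every $p$-core $\kappa$.

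Weak $p$-positivity means that for each $n$ the function $w\mapsto\prod_j\pp_{k_j}(\phi)$ on $p$-regular $w\in S_n$, where the $k_j$ are the cycle lengths, is a nonnegative combination of irreducible Brauer characters. It is preserved by products of series, by $x\mapsto bx$ with $b>0$, and by termwise products of the sequences $(\pp_k)_{k\in\K}$.

\begin{lem}\label{elem}
(a) The polynomials $\Pi_\theta$ are multiplicatively independent.

(b) Every fibre has a point at which no $\Pi_\theta(bx)$ with restricted $\theta$ and $b>0$ vanishes. Hence the restricted $\Pi_\theta$ are independent modulo $\sim$, and their products have trivial twisted part.

(c) There is $c=c(p)>0$ such that $\pp_1(\Pi_\theta)\ge c\deg\Pi_\theta$ for all restricted $\theta$.
\end{lem}
\begin{proof}
The multiset $B_\theta$ lies in the arc $|\arg\beta|\le\pi\theta$ and contains $e^{\pi\ii\theta}$ exactly once. This gives (a) and (b). In (c), $\pp_1(\Pi_\theta)$ is a product over the digits. The first factor is $\sin((d_1+1)\pi/p)/\sin(\pi/p)\ge1$. For $s\ge2$ the factor is at least $(d_s+1)\cos(\pi(p-1)/p^s)$.
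\end{proof}

\subsection{Branching graphs and multiplicativity}
Let $\PP^G$ be the set of $\phi$ with $\phi(1)=1$ such that $\prod_{i\le N}\phi(x_i)$ is positive for $G(N)$ for all $N$.

\begin{lem}\label{closed}
The following hold for $G(N)$ and for finite products of such groups.

(a) If $\sum|c_\lambda|\dim L(\lambda)<\infty$ and $\sum c_\lambda\chi_\lambda=0$, then all $c_\lambda=0$.

(b) A uniform limit of positive functions is positive.
\end{lem}
\begin{proof}
(a) For a finite set $\Lambda$, the $L(\lambda)$ with $\lambda\in\Lambda$ stay simple and distinct on the group of points over a large finite field. Comparing Brauer characters gives $|c_\lambda|\le\sum_{\mu\notin\Lambda}|c_\mu|\dim L(\mu)$ for $\lambda\in\Lambda$. Now enlarge $\Lambda$.

(b) It suffices to show that tightness of the weight distributions implies tightness of the highest weights. The central character can be read off from any weight. On the derived group, write a nontrivial $L(\lambda)$ as $L'\otimes L(\mu)^{[s]}$, where $\mu\ne0$ is restricted and the twist $s$ is maximal. Distinct weights of the second factor are at distance at least $p^s$. So a proportion at least $1/\dim L(\mu)$ of the weights of $L(\lambda)$ have norm at least $p^s/2$. There are finitely many possible $\mu$, and the claim follows.
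\end{proof}

\begin{prop}\label{mult}
The extreme characters of $G(\infty)$ are the products $\prod\phi(x_i)$ with $\phi\in\PP^G$. Every character is a unique mixture of them. Each of them is a limit \eqref{limit}, and each limit \eqref{limit} is a character.
\end{prop}
\begin{proof}
A character is the generating function of an exchangeable sequence $\xi_1,\xi_2,\dots$ in $\frac12\Z$. Conditionally on $\xi_{N+1},\dots,\xi_M$, the generating function of $\xi_1,\dots,\xi_N$ is positive, since a weight space for the last $M-N$ coordinates is a $G(N)$-module. As $M\to\infty$ it converges almost surely to $\prod\phi(x_i)$, where $\phi$ is the random law in de Finetti's theorem. By Lemma \ref{closed}(b), $\phi\in\PP^G$ almost surely. The first two claims follow from uniqueness in de Finetti's theorem.

By Lemma \ref{closed}(a), characters are the coherent systems for the Markov kernels
\[
\Lambda^{N+1}_N(\lambda,\mu)=[L(\lambda)|_{G(N)}:L(\mu)]\dim L(\mu)/\dim L(\lambda).
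\]
So the third claim is the inclusion of the minimal boundary in the Martin boundary \cite[Thm.~6.1]{OO1}. The last claim is Lemma \ref{closed}(b).
\end{proof}

\section{Construction of the characters}\label{sec:constr}

The next proof uses a rank function in the spirit of \cite{CL}.

\begin{lem}\label{ext}
Let $H$ be a connected semisimple group. Let $d\ge0$ be a function on its tilting modules that is additive under $\oplus$ and multiplicative under $\otimes$, with $d(\Bbbk)=1$. Then $d$ extends, with the same properties, to all finite-dimensional $H$-modules.
\end{lem}
\begin{proof}
Modulo the radical of the category of tilting modules, a morphism $f$ is a family of matrices $f_\lambda$, one for each indecomposable $T(\lambda)$. Put
\[
\iota(f)=\sum_\lambda d(T(\lambda))\operatorname{rank}f_\lambda,\qquad
\rho(f)=\sup_{d(T)>0}\iota(f\otimes1_T)/d(T).
\]
The ratio does not decrease when $T$ is replaced by $T\otimes T'$, so the supremum is a limit. Hence $\rho$ is additive for direct sums, $\rho(f+g)\le\rho(f)+\rho(g)$, and $\rho(f\otimes1_T)=\rho(f)d(T)$.

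For a bounded complex $(C,\partial)$ of tilting modules put $\tilde d(C)=\sum_id(C^i)-2\rho(\partial)$. This is nonnegative since $\partial^2=0$. It is additive and vanishes on contractible complexes, so it is a homotopy invariant. Also $\tilde d(C\otimes T)=\tilde d(C)d(T)$.

Choose $T$ attaining $\rho(\partial)$ up to $\varepsilon$, and remove the contractible summands from $C\otimes T$. The remaining complex $C_1$ has $\rho(\partial_1)\le\varepsilon d(T)$. Do the same for a second complex $C'$. By subadditivity, the differential of $C_1\otimes C_1'$ has $\rho=O(\varepsilon)d(T)d(T')$. Therefore $\tilde d(C\otimes C')=\tilde d(C)\tilde d(C')+O(\varepsilon)$, and $\tilde d$ is multiplicative. Finally, every module is isomorphic in the derived category to a bounded tilting complex, unique up to homotopy.
\end{proof}

\begin{cor}\label{constr}
Let $t$ be a point of the complex torus of $H$ at which all tilting characters are nonnegative, and extend $d(T)=\ch T(t)$ by Lemma \ref{ext}. For an $H$-module $X$ put $\phi_X=\sum_jd(\bigwedge^jX)x^j$.

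(a) The polynomial $\phi_X$ is $p$-positive, of degree $\dim X$. If $X$ is symplectic, then $\widehat\phi_X\in\PP^C$. If $X$ is orthogonal and $p$ is odd, then $\widehat\phi_X\in\PP^D$.

(b) If $X\otimes T$ is tilting for some tilting $T$ with $d(T)>0$, then $\phi_X\sim\prod_\nu(1+\nu(t)x)$, the product being over the weights of $X$.
\end{cor}
\begin{proof}
Part (a) is \eqref{howeid}. For a restricted partition $\mu$ of $n$, the weight $(1^n)$ occurs in $L(\mu)$, so $M_\mu(X)$ is a summand of $X^{\otimes n}$. Then $M_\mu(X)\otimes T^{\otimes n}$ is tilting, and $d(M_\mu(X))=\ch M_\mu(X)(t)$. Part (b) now follows from \eqref{howeid} and \eqref{span}.
\end{proof}

Take $H=SL(2)$ and $t=\operatorname{diag}(q,q^{-1})$ with $q=e^{\pi\ii/p^m}$, and write $St_s=L(p^s-1)$. For $j<p^m-1$, all Weyl factors of $T(j)$ have positive character at $t$. For $j\ge p^m-1$, the character of $T(j)$ is divisible by that of $St_m$, which vanishes at $t$. So the corollary applies.

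Moreover, the hypothesis of (b) holds for $X=L(n)$ with $n<p^m$. Indeed, $L(n)=\bigotimes_{s<m}L(n_s)^{[s]}$, each $L(n_s)^{[s]}\otimes St_s$ is a simple Weyl module, and $d(St_s)>0$ for $s<m$.

\begin{prop}\label{suff}
Every $\Pi_\theta$ is $p$-positive. All functions in Theorems \ref{thmA} and \ref{thmBCD} belong to the corresponding set $\PP^G$.
\end{prop}
\begin{proof}
Let $\theta=n/p^m$ be restricted. Then $\phi_{L(n)}\sim\Pi_\theta$, the two polynomials have equal degrees, and $\Pi_\theta$ has trivial twisted part. So $\phi_{L(n)}=\Pi_\theta$. For odd $p$ the module $L(n)$ has an invariant form of sign $(-1)^n=(-1)^{\sum d_s}$. For $p=2$ it is symplectic when $n>0$. Frobenius twists and \eqref{twist} cover the other indices.

For $p=2$ we add three facts. We have $\widehat\Pi_0\in\PP^D$ by the spin module. We have $\widehat\Pi_{1/2}\in\PP^C$ because $\prod(x_i+x_i^{-1})$ is the character of the last fundamental simple module. And $\PP^C\subset\PP^D$ because $SO(2N)\subset Sp(2N)$. Thus $\widehat\Pi_\theta\in\PP^G$ for all allowed $\theta$ and all $p$.

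The series $e^{\gamma x}$ with $\gamma\ge0$ is $p$-positive, by tensor powers of the natural module. The sets $\PP^G$ are closed under products, twists, inversion of $x$ and uniform limits. Finally, $\psi\in\PP^A$ implies $\psi(x)\psi(x^{-1})\in\PP^C\cap\PP^D$ by restriction from $GL(2N)$.
\end{proof}

In particular, $\Pi_\theta$ has nonnegative coefficients. Also, if $\phi$ is weakly $p$-positive, then so is $\phi\otimes B_\theta$, since its power sums are $\pp_k(\phi)\pp_k(\Pi_\theta)\pp_k(1+x)$.

\section{One-sided series}\label{sec:one}

\subsection{Statements of results}
\begin{thm}\label{one}
(a) A weakly $p$-positive series is equivalent to $e^{\gamma x}\prod_i\Pi_{\theta_i}(b_ix)$, where $\gamma\ge0$, the $\theta_i$ are restricted, $b_i>0$ and $\sum b_i\deg\Pi_{\theta_i}<\infty$.

(b) A $p$-positive polynomial with all zeros on $\T$ is a product of polynomials $\Pi_\theta$.

(c) For $s\ge0$ let $\Psi_s$ be a finite product of integer powers of restricted $\Pi_\theta$. If $\prod_s\Psi_s(x^{p^s})$ is $p$-positive, then all the exponents are nonnegative.
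\end{thm}

\subsection{Determinantal operations}
For $\phi=\sum h_nx^n$ put $g_{ab}(z)=\sum_nh_{pn+a-b}z^n$. Let $D_j=\det[g_{ab}]_{a,b=1}^j$ for $1\le j\le p$, and $D_0=D_{-1}=1$. Define
\[
R_j\phi(z)=\frac{D_{j+1}D_{j-1}}{D_j^2}\big((-1)^jz\big),\qquad 0\le j<p .
\]

\begin{prop}\label{ops}
If $\phi$ is $p$-positive, then so is $R_0\phi$. If $\phi$ is weakly $p$-positive, then $R_j\phi$ is $p$-positive for $1\le j<p$.
\end{prop}
\begin{proof}
The operation $R_0$ is Frobenius contraction \cite{GK}. Its positivity is Lemma \ref{stblock} with $r=p$ and $n_j=p(j-1)$, applied in each degree.

Fix a partition $\nu$. Let $\kappa$ be a $p$-core whose abacus has $k_a$ beads on runner $a=0,\dots,p-1$, where $k_0$ and all $k_{a+1}-k_a$ exceed $2|\nu|+2$. Fix $a=p-1-j$. Let $\kappa(\alpha,\beta)$ have core $\kappa$, quotient $\alpha$ on runner $a$, quotient $\beta$ on runner $a+1$, and empty quotient elsewhere. Turner \cite[Thm.~132, Cor.~134]{T} proved that the decomposition matrix of such a block is the Littlewood--Richardson matrix of Chuang--Tan and Leclerc--Miyachi multiplied by decomposition matrices of Schur algebras; see also \cite{KM}. The column that we need reads
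\begin{equation}\label{turner}
I_{\kappa(\nu,\varnothing)}=\sum_{\alpha,\beta}\langle I_\nu,s_\alpha s_{\beta'}\rangle\,s_{\kappa(\alpha,\beta)}\in\mathcal K .
\end{equation}

We skew this by $s_\kappa$. For $\lambda$ in the block, $s_{\lambda/\kappa}=\det[h_{l-l'}]$, where $l$ and $l'$ run over the beads of $\lambda$ and $\kappa$. Cut the abacus into horizontal bands midway between consecutive $k_b$. The matrix is block triangular with respect to the bands.

In the band containing $k_b$, the runners after $b$ are full and those before $b$ are empty. The matrix between two runners is the truncated triangular Toeplitz matrix of the corresponding series $g$, and truncation respects products. So the full runners contribute determinant $1$, and their Schur complement is the Toeplitz matrix of $D_{p-b}/D_{p-b-1}$. Sorting the beads by runners gives the sign $(-1)^{p-b-1}$ for each box of the quotient $\lambda^b$. Therefore
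\[
s_{\lambda/\kappa}(\phi)=\prod_bs_{\lambda^b}(\vartheta_b),\qquad
\vartheta_b(z)=\frac{D_{p-b}}{D_{p-b-1}}\big((-1)^{p-b-1}z\big).
\]
Thus the skewed \eqref{turner} takes the value $I_\nu\big(\vartheta_a(z)/\vartheta_{a+1}(-z)\big)=I_\nu(R_j\phi)$, and this value is nonnegative.
\end{proof}

\begin{lem}\label{orders}
Let $\phi$ be meromorphic on $\C$ and $z\ne0$. For all but countably many $\varepsilon$, the function $D_j$ of $\phi e^{\varepsilon x}$ has order at $z$ equal to the sum of the $j$ smallest orders of $\phi$ on the fibre over $z$.
\end{lem}
\begin{proof}
We have $g_{ab}=\frac1p\sum_{x^p=z}x^{b-a}\phi(x)e^{\varepsilon x}$. The Cauchy--Binet formula gives
\[
D_j=\sum_Sc_S\prod_{x\in S}\phi(x)e^{\varepsilon x},
\]
where $S$ runs over the $j$-subsets of the fibre and the $c_S$ are positive constants. Since $p$ is prime, different $S$ have different sums. So the coefficient of the predicted order is a nonzero exponential polynomial in $\varepsilon$.
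\end{proof}

\subsection{Analytic continuation}
We use the generalized Euclidean algorithm, which is applied to polynomials in \cite{HKK}.

\begin{lem}\label{sector}
If $\phi$ is weakly $p$-positive and $\varepsilon>0$, then $\phi e^{\varepsilon x}$ is equivalent to a real entire function $\Phi$ such that $|\Phi(x_{j+1})|\le C|\Phi(x_j)|$ on every fibre, with $C=C(p)$.
\end{lem}
\begin{proof}
\emph{Step 1.} Evaluate symmetric functions at $\phi e^{\varepsilon x}=\sum h_nx^n$. For a $p$-core $\kappa$ we have $s_\kappa=\sum_\mu s_{\kappa/\mu}(\phi)s_\mu(e^{\varepsilon x})>0$. Put $F_i=\sum_nh_{pn+i}z^n$ for $0\le i<p$, and continue by
\[
zF_{i+p}=F_i-\frac{F_i(0)}{F_{i+1}(0)}F_{i+1}.
\]
Write $n=i+(N-1)(p-1)$ with $1\le i<p$, and let $\kappa$ be the $p$-core $(n,n-p+1,\dots,i)$. Then $s_\kappa=\det[h_{i+pa-b}]_{a,b=0}^{N-1}$. The columns list the initial coefficients of
\[
F_i,\dots,F_0,\ zF_{p-1},\dots,zF_0,\ z^2F_{p-1},\dots.
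\]
Each step of the recursion subtracts from some columns a multiple of the preceding column. When $F_i$ is the only column not divisible by $z$, expand along the first row and continue. By induction on $n$ this gives
\[
s_\kappa=F_i(0)F_{i+p-1}(0)\cdots F_n(0),\qquad s_{\kappa+(p)}/s_\kappa=F_n'(0)/F_n(0).
\]
In particular all $F_n(0)>0$, so the recursion never stops.

\emph{Step 2.} The last ratio is bounded below. Indeed, $h_p-\pp_p/p+C_0\pp_1^p\in\mathcal K$ for large $C_0$, by \eqref{span}. Multiply by $s_\kappa$ and project to the block with core $\kappa$. The Pieri and Murnaghan--Nakayama rules give $s_{\kappa+(p)}\ge(\pp_p/p-C_0\pp_1^p)s_\kappa$.

The series $G_i=F_i/F_i(0)$ satisfy $G_i=G_{i+1}+a_izG_{i+p}$ with $a_i>0$. Since $\sum_{i<n}a_i=G_0'(0)-G_n'(0)$, we get $\sum a_i<\infty$.

Solve the same recursion backwards from $G_i^{(n)}=1$ for $i\ge n$. The resulting polynomials increase coefficientwise with $n$ and are dominated by $\prod_j(1+a_jz)$. They converge to entire solutions $G_i^\infty$. For any solution with constant terms $1$, the ratios $w_i=G_i/G_{i+1}$ satisfy
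\begin{equation}\label{ratios}
w_i=1+a_iz/(w_{i+1}\cdots w_{i+p-1}),
\end{equation}
which determines them as power series. Hence $\Phi=\sum_{i<p}h_ix^iG_i^\infty(x^p)\sim\phi e^{\varepsilon x}$.

\emph{Step 3.} Let $0\le\arg x<\pi/p$ and $z=x^p$. For the truncated solutions, downward induction in \eqref{ratios} gives $\arg w_i\ge0$ and $\arg w_i+\dots+\arg w_{i+p-1}\le\arg z$. So the $p$ numbers $h_ix^iG_i^{(n)}(z)$ lie in an angle of size $\pi-\pi/p$. Passing to the limit and using conjugation, we obtain
\begin{equation}\label{sec1}
\sin(\pi/2p)\,|\Phi(y')|\le|\Phi(y)|\qquad\text{if }y'^p=y^p,\ |\arg y|\le\pi/p .
\end{equation}
This is a statement about ratios on a fibre, so it depends only on the equivalence class. Apply it to $(\phi e^{\varepsilon x})\otimes B$ with $B=B_{(j-1)/p}$ and $1\le j<p$, which is a series of the same kind. We have $\{x_1,\dots,x_j\}=yB$ and $\{x_1,\dots,x_{j-1},x_{j+1}\}=y'B$ with $y,y'$ as in \eqref{sec1}. Cancelling the common factors proves the lemma.
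\end{proof}

\subsection{Proofs of results}
\begin{proof}[Proof of Theorem \ref{one}]
\emph{Step 1.} Call a finitely supported function $m:\T\to\Z_{\ge0}$ \emph{admissible} if, for each countable $\Gamma\subset\T$, some $p$-positive function meromorphic on $\C$ has orders $m$ on $\Gamma$. By Lemma \ref{sector}, such an $m$ satisfies $m(x_1)\le\dots\le m(x_p)$ on every fibre. With the convention $m(x_0)=0$, define
\[
\delta_jm\big((-1)^jx_1^p\big)=m(x_{j+1})-m(x_j),\qquad0\le j<p .
\]
By Proposition \ref{ops} and Lemma \ref{orders}, each $\delta_jm$ is admissible. The total masses satisfy $|m|=\sum_j(p-j)|\delta_jm|$.

We recover $m$ by replacing each point of $\delta_jm$ with $x_{j+1},\dots,x_p$, the $p-j$ points of its fibre closest to $-1$. From the definition of $B_\theta$, this replacement takes the zeros of $\Pi_\theta$ to those of $\Pi_{(p-1-j+\theta)/p}$.

We claim that an admissible $m$ is the zero divisor of a product of $\Pi_\theta$, and use induction on $|m|$. If $m$ is supported at $-1$, take a power of $\Pi_0$. If $\delta_jm\ne0$ for some $j<p-1$, then all the $\delta_im$ have smaller mass, and the replacement rule finishes the proof. Otherwise, passing to $\delta_{p-1}m$ preserves the mass and multiplies all angular distances from $-1$ by $p$. This can happen only finitely many times in a row. The claim follows, and with it part (b).

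\emph{Step 2.} Let $\phi$ be weakly $p$-positive, and let $\Phi$ be as in Lemma \ref{sector}. Let $m$ be the zero divisor of $\Phi$ on a circle centred at $0$, rescaled to $\T$. As above, $\delta_jm$ is admissible for $j\ge1$. So, up to a function constant on fibres, the divisor of $\Phi$ is a sum of divisors of polynomials $\Pi_{\theta_i}(b_ix)$ with restricted $\theta_i$.

Put $J[\phi](y)=\phi(\zeta y)/\phi(\zeta^{-1}y)$. Then
\[
\log J[\phi]=2\ii\sum_k\sin(k\pi/p)\,\pp_k(\phi)\,y^k/k,
\]
so $J[\phi]$ encodes exactly the equivalence class of $\phi$. By Lemma \ref{sector}, $J[\phi e^{\varepsilon x}]$ is meromorphic on $\C$, unimodular on $\R$ and bounded in the upper half-plane. Hence it is bounded there by $1$. Letting $\varepsilon\to0$ shows that $J[\phi]$ is a meromorphic inner function.

In particular each $J[\Pi_{\theta_i}(b_ix)]$ is a finite Blaschke product, and together these have the same zeros as $J[\phi]$. The factorization of inner functions gives $J[\phi]=e^{\ii ay}\prod_iJ[\Pi_{\theta_i}(b_ix)]$ with $a\ge0$. Comparing Taylor coefficients and using Lemma \ref{elem}(c) proves (a).

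\emph{Step 3.} For (c), assume more generally that $E\prod_s\Psi_s(x^{p^s})$ is $p$-positive, where $E$ is entire and has no zeros at roots of unity. Apply (a) to $E\Psi_0$ and compare orders at roots of unity. By Lemma \ref{elem}(b), the exponents in $\Psi_0$ are nonnegative.

Now multiply by $e^{\varepsilon x}$ and apply $R_0$. The result $R_0(E\Psi_0e^{\varepsilon x})\prod_s\Psi_{s+1}(z^{p^s})$ is $p$-positive. By Lemmas \ref{elem}(b) and \ref{orders}, its first factor has no zeros at roots of unity for suitable $\varepsilon>0$. Repeat the argument.
\end{proof}

\section{Type A characters: proofs of results}\label{sec:A}

\subsection{Restriction to wreath products}
In this subsection $G$ is any of $A,C,D$, and $\phi\in\PP^G$ has integer exponents. In type $D$ we may therefore replace $Spin(2N)$ by $SO(2N)$. Restriction to the Levi subgroup $GL(N)$ shows that also $\phi\in\PP^A$. For $k\in\K$ put
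\[
\NN_k\phi(z)=\prod_{x^k=z}\phi(x).
\]

\begin{lem}\label{wreath}
For every $N$ there is an expansion
\[
\prod_{i=1}^N\NN_k\phi(z_i)=\sum_\lambda a_\lambda(k)\chi_\lambda(z),\qquad\sum_\lambda|a_\lambda(k)|\dim L(\lambda)\le1 .
\]
For each $\lambda$, the numbers $a_\lambda(k)$, $k\in\K$, are the power sums of a weakly $p$-positive series.
\end{lem}
\begin{proof}
Embed $\Bbbk^*$ in $\T$, so that formal characters give Brauer characters. Consider $G(N)^n\rtimes S_n\subset G(Nn)$. Let $w\in S_n$ have cycle lengths $k_1,\dots,k_l\in\K$. Let $t\in G(N)^n$ have a torus element $t_j$ at one position of the $j$-th cycle and $1$ elsewhere. Then $tw$ is conjugate to the torus element whose coordinates are all the $k_j$-th roots of the coordinates $t_{ji}$. So the positive function $\prod\phi$ on $G(Nn)$ takes the value $\prod_{j,i}\NN_{k_j}\phi(t_{ji})$ at $tw$.

By Clifford theory, a simple module $M$ of the wreath product is induced from the stabilizer of an outer product of simple $G(N)$-modules. Its Brauer character at $tw$ is a linear combination of products $\prod_j\chi_{\mu_j}(t_j)$. The absolute values of the coefficients, weighted by $\prod_j\dim L(\mu_j)$, add up to at most $\dim M$. The term with all $\mu_j=\lambda$ occurs only for $M=L(\lambda)^{\otimes n}\otimes U$ with $U$ a simple $S_n$-module. Its coefficient is then the Brauer character of $U$ at $w$.

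Decompose the restriction of $\prod\phi$ into such characters. Taking a single cycle gives the stated expansion, since $\Bbbk^*$ is dense in $\T$. For general $w$, Lemma \ref{closed}(a) identifies the coefficient of $\prod_j\chi_\lambda(t_j)$ with $\prod_ja_\lambda(k_j)$. So this class function is a nonnegative combination of irreducible Brauer characters of $S_n$.
\end{proof}

For restricted $\theta$, the function $\tau_\theta(k)=\pp_k(\Pi_\theta)$ on $\K$ is periodic. Let $\OO$ be the $\Z$-span of the $\tau_\theta$, and $\OO_+$ their $\Z_{\ge0}$-span. By Lemma \ref{elem}, the $\tau_\theta$ are linearly independent, and there is a constant $C$ with $1\le Cc(1)$ and $\|c\|_\infty\le Cc(1)$ for all nonzero $c\in\OO_+$. By Theorem \ref{one}(a), the power sums $a(k)$ of a weakly $p$-positive series have an expansion
\begin{equation}\label{expand}
a(k)=\sum_we^{-kw}c_w(k)\quad(k\ge2),\qquad c_w\in\OO_+,\qquad\sum_we^{-w}c_w(1)\le a(1).
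\end{equation}
Only finitely many real exponents $w$ lie below any bound. Convergent expansions of this kind with periodic coefficients are unique: consider the first nonzero term and let $k\to\infty$ in a progression. Applying \eqref{expand} to the sequences $1$ and $\tau_\theta\tau_{\theta'}$ shows that $\OO$ is a unital ring.

Apply this to the Fourier coefficients of $\NN_k\phi$. We obtain a formal series
\[
F(k;z,u)=\sum_wu^wF_w(k;z),\qquad F_w\in\OO_+[z^{\pm1}],
\]
with finitely many $w$ below any bound, such that $F(1;1,e^{-1})\le1$ and $\NN_k\phi(z)=F(k;z,e^{-k})$ for $k\ge2$. Uniqueness of expansions gives two further properties. First, $\NN_l\NN_k=\NN_{lk}$ gives
\begin{equation}\label{norm}
\NN_lF(k;z,u)=F(lk;z,u^l),\qquad k,l\in\K .
\end{equation}
Second, Lemma \ref{wreath} and \eqref{expand} give
\begin{equation}\label{coefpos}
\text{every coefficient of $u^w$ in }\textstyle\prod_{i=1}^NF(1;z_i,u)\text{ is positive for }G(N).
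\end{equation}
In both cases we compare coefficients for $k\ge2$ and then reach $k=1$ by periodicity.

\begin{lem}\label{lead}
The lowest coefficient of $F(1;z,u)$ is $z^mP(z)$, where $P$ is a product of polynomials $\Pi_\theta$. After normalization it belongs to $\PP^G$.
\end{lem}
\begin{proof}
Call this coefficient $f$. The second claim follows from \eqref{coefpos}. By \eqref{norm}, $\NN_lf$ is periodic in $l$. So the zeros of $f$ are roots of unity, and its lowest coefficient, being positive, equals $1$. Apply Theorem \ref{one}(b).
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
We need one more lemma.

\begin{lem}\label{nonvan}
Let $r$ be a power of $p$. Let $\Psi\in1+x\R[x]$ have degree $n$ and no nonconstant factor in $\R[x^r]$. Then $I_\mu(\Psi)\ne0$ for some $r$-restricted $\mu$ with $\mu_1=n$.
\end{lem}
\begin{proof}
Write $\Psi=\prod(1+\beta x)$. The monomials $x^l$ with $r\nmid l$ span $\R[x]/\prod(x-\beta)$. Otherwise some nonzero proper fraction with denominator $\Psi(-x)$ would be a function of $x^r$, contrary to the hypothesis.

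Choose a basis among these monomials greedily, by increasing $l$. If $x^l$ is rejected, then so is $x^{l+r}$. So the chosen exponents form the set of beads of an $r$-core $\kappa'$, which has $n$ nonzero parts since $0$ is not chosen. As they form a basis, $s_\kappa(\Psi)=s_{\kappa'}(\beta)\ne0$.

The function $s_\kappa$ involves no $\pp_{rk}$. By \eqref{span} and unitriangularity, it is a combination of $I_\mu$ with $\mu\ge\kappa$ and $\mu$ $r$-restricted. One of these is nonzero at $\Psi$, which forces $\mu_1\le n=\kappa_1$.
\end{proof}

By Propositions \ref{mult} and \ref{suff}, it remains to show that each $\phi\in\PP^A$ has the form \eqref{formA} in a unique way. Multiply $\phi$ by a positive constant and a power of $x$ so that $F(k;z,u)=\NN_kP(z)+(\text{positive powers of }u)$.

\medskip
\emph{Step 1: a product with integer exponents.} We claim that
\begin{equation}\label{formal}
F(k;z,u)=\NN_kP(z)\prod_{\theta,w,j}\big[(\NN_k\Pi_\theta)(u^wz^j)\big]^{n(\theta,w,j)},
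\end{equation}
where $\theta$ is restricted, $w>0$, $j\in\{\pm p^s\}$, and the exponents are integers, finitely many of them nonzero for bounded $w$. Each bracket equals $1+\tau_\theta(k)u^wz^j+\cdots$ and satisfies \eqref{norm}. Its coefficients lie in $\OO$, by Lemma \ref{wreath} applied to $\Pi_\theta$.

Let $F'$ be a finite product of this form, with $F-F'=u^wE(k;z)+\cdots$. By \eqref{norm}, $\NN_lF-\NN_lF'=O(u^{lw})$. The coefficient of $u^w$ gives
\[
\sum_{x^l=z}\frac{E(k;x)}{\NN_kP(x)}=0\qquad(l\in\K,\ l>1).
\]
The possible poles of this fraction are roots of unity of order dividing twice a power of $p$. For odd $l$ they have distinct $l$-th powers, so they cannot cancel in the sum. Hence the fraction is a Laurent polynomial. Its coefficients lie in $\OO$ because $\NN_kP(0)=1$.

The same identity shows that no exponent of this Laurent polynomial is divisible by any $l>1$ in $\K$. So only the exponents $\pm p^s$ occur, and finitely many further brackets remove the discrepancy. All exponents of $u$ stay in the discrete semigroup generated by those of $F$, so the process converges. This proves \eqref{formal}, and shows that the $n(\theta,w,j)$ are unique.

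\medskip
\emph{Step 2: the exponents are nonnegative.} Put $k=1$ and group the factors by $\sigma=w/|j|$:
\[
F(1;z,u)=P(z)\prod_{\sigma>0}F_\sigma^+(u^\sigma z)F_\sigma^-(u^\sigma/z).
\]
Each $F_\sigma^\pm$ is a product of the kind in Theorem \ref{one}(c), so it suffices to show that it is $p$-positive. By symmetry we treat the plus sign.

Fix a power $r>\deg P$ of $p$. Let $\Phi_\sigma^\pm$ be the polynomial with constant term $1$ and no nonconstant factor in $\R[x^r]$ such that $F_\sigma^\pm/\Phi_\sigma^\pm\in\R[[x^r]]$. It depends only on the factors with $|j|<r$. So $\Phi_\sigma^\pm\ne1$ for only finitely many $\sigma$ below any bound. Put
\[
\Phi(z)=P(z)\prod_\sigma\Phi_\sigma^+(u^\sigma z)\Phi_\sigma^-(u^\sigma/z),\qquad\prod_{i=1}^N\Phi(z_i)=\sum_\nu c_\nu(u)\chi_\nu(z).
\]
The ratio $F/\Phi$ depends only on $z^r$ and $u$, and equals $1$ at $u=0$. By \eqref{steinberg} and \eqref{coefpos}, for each $r$-restricted $\lambda$,
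\begin{equation}\label{leadpos}
\text{the lowest $u$-coefficient of }\textstyle\sum_\eta c_{\lambda+r\eta}(u)\chi_\eta\text{ is positive.}
\end{equation}

Let $v:\Z\to[0,\infty]$ be the Newton polygon of $\Phi$ with respect to $u$, and put $v(\nu)=\sum_iv(\nu_i)$. The function $v$ is convex and vanishes exactly on $[0,\deg P]$. Inverting the unitriangular matrix of weight multiplicities expresses $c_\nu$ through the coefficients of $z^{\nu'}$ with dominant $\nu'\ge\nu$. By convexity, $c_\nu=O(u^{v(\nu)})$.

Let $\Psi_0=P$, and let $\Psi_1,\Psi_2,\dots$ be the nontrivial $\Phi_\sigma^+$ in order of increasing $\sigma$. They correspond to consecutive edges $[a_j,a_{j+1}]$ of $v$, with $a_0=0$. Along the $j$-th edge, the leading coefficients of $\Phi$ are a nonzero multiple of the coefficients of $\Psi_j$.

Fix $J\ge1$. For $j<J$ choose $\mu^j$ for $\Psi_j$ by Lemma \ref{nonvan}. Let $\mu^J$ be any $r$-restricted partition with $\mu^J_1\le\deg\Psi_J$, padded with zeros to a fixed length. Form $\lambda$ from the blocks of rows
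\[
a_J+\mu^J,\quad a_{J-1}+\mu^{J-1},\quad\dots,\quad\mu^0,
\]
padding the last block with a large number of zeros. Then $\lambda$ is $r$-restricted.

For every signature $\eta\ne0$ we have $v(\lambda+r\eta)>v(\lambda)$. Indeed, if $\eta$ is negative in a nonzero row of $\lambda$, then all the zero rows become at most $-r$, and there are many of them. Otherwise no term of $v(\lambda)$ decreases and at least one increases. By \eqref{leadpos}, the coefficient of $u^{v(\lambda)}$ in $c_\lambda$ is nonnegative.

Now let $\nu\ge\lambda$ be dominant, and let $\sigma(i)$ be the slope of the edge attached to row $i$. Then
\[
v(\nu)-v(\lambda)\ge\sum_i\sigma(i)(\nu_i-\lambda_i)\ge0 .
\]
Equality holds throughout exactly when each $\nu_i$ lies in its edge and $\nu-\lambda$ has zero sum on each block. By Smith's theorem, the coefficient of $u^{v(\lambda)}$ can be computed block by block. It equals $C\prod_{j\le J}I_{\mu^j}(\Psi_j)$, where $C\ne0$ does not depend on $\mu^J$.

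Taking $\mu^J=\varnothing$ shows that $C\prod_{j<J}I_{\mu^j}(\Psi_j)>0$. Hence $I_\mu(\Psi_J)\ge0$ for all $r$-restricted $\mu$, the value being zero when $\mu_1>\deg\Psi_J$. By \eqref{span}, $I_\mu(F_\sigma^+)=I_\mu(\Phi_\sigma^+)\ge0$ for these $\mu$. As $r$ is arbitrarily large, $F_\sigma^+$ is $p$-positive.

\medskip
\emph{Step 3: return to $\phi$.} Put
\[
\phi_*(x)=P(x)\prod_{\theta,w,j}\Pi_\theta(e^{-w}x^j)^{n(\theta,w,j)}.
\]
All factors have nonnegative coefficients and $F(1;1,e^{-1})<\infty$, so the product converges absolutely on $\T$. By Lemma \ref{elem}(c), we may substitute $u=e^{-k}$ in \eqref{formal}. This gives $\NN_k\phi_*=\NN_k\phi$ for all $k>1$ in $\K$.

The function $g=\phi/\phi_*$ is continuous on $\T$ away from the zeros of $P$, and $\prod_{\omega^k=1}g(\omega x)=1$. Fix $x$. For a large prime $k$, the points $\omega x$ with $\omega\ne1$ are not zeros of $P$. This shows first that $g$ has no zeros on its domain, and then that it extends to a continuous zero-free function on $\T$. Its winding number is zero.

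The Fourier coefficients of $\log g$ are real, and they vanish at the nonzero multiples of every $k>1$ in $\K$. So $\log g$ has Fourier series
\[
\text{const}+\sum_s(\gamma_s^+x^{p^s}+\gamma_s^-x^{-p^s}).
\]

\emph{Step 4: $\gamma_s^\pm\ge0$.} Put $r=p^{s+1}$. Write $\phi(x)=\Phi(x)\psi(x^r)$, where $\Phi$ collects $P$ and the factors in $x^{\pm1},\dots,x^{\pm p^s}$. Then $\Phi$ is holomorphic on $\C^*$, while $\psi$ is continuous on $\T$ and $\psi(1)>0$.

Let $f_n(z)=\frac1r\sum_{x^r=z}x^n\Phi(x)$, so that $f_{n+r}=zf_n$. We have $f_0(1)>0$, since the constant term of $\phi$ is positive by our normalization. By Lemma \ref{stblock}, the Wronskian of $f_{n_1},\dots,f_{n_N}$ at $z=1$ is nonnegative whenever $n_1<\dots<n_N$.

Fix $0<n<r$ and $a,b\ge0$. Use the function $f_n$ together with the $z^if_0$ for $-a<i\le b$. With $S=f_n/(zf_0)=\sum_jm_j(1-z)^j$, we obtain
\[
(-1)^b(z^aS)^{(a+b)}(1)\ge0,\qquad\text{that is,}\qquad\sum_l(-1)^l\binom al m_{b+l}\ge0 .
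\]
These are Hausdorff's moment conditions (compare \cite{So}). So $S(z)=\int_0^1(1-t+tz)^{-1}d\mu(t)$ for a positive measure $\mu$, and $S\ge0$ on $(0,\infty)$. Since $\Phi(x)=\sum_{n=0}^{r-1}x^{-n}f_n(x^r)$, it follows that
\[
|\Phi(e^{2\pi\ii/r}x)|\le|\Phi(x)|\qquad(x>0).
\]
Up to a factor with a nonzero limit at infinity, $\Phi=e^{\gamma_s^+x^{p^s}}\Phi_1$, where $\Phi_1$ is entire and $\log|\Phi_1(x)|\le o(|x|^{p^s})$. If $\gamma_s^+<0$, the last inequality makes $\Phi_1$ decay like $e^{-c|x|^{p^s}}$ along a ray. This is impossible for a nonzero entire function of minimal type, whose indicator vanishes identically. The minus sign is symmetric.

Since $\log g$ is continuous, its nonnegative Fourier coefficients are summable. With \eqref{twist}, this proves \eqref{formA}.

\medskip
\emph{Step 5: uniqueness.} For a function \eqref{formA}, the series $F$ is the corresponding product \eqref{formal}, up to the normalization made above. Its lowest coefficient determines $m$ and the factors with $b=1$, by Lemma \ref{elem}(a). Step 1 determines the factors with $b<1$. What remains determines the $\gamma_s^\pm$. \qed

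\section{Type B-C-D characters: proofs of results}\label{sec:BCD}

\subsection{Reduction to polynomials}
Let $\phi\in\PP^G$ with $G=C$ or $D$. Restriction to the Levi subgroup shows that $\phi$ or $x^{1/2}\phi$ lies in $\PP^A$. Since $\phi(x)=\phi(1/x)$, Theorem \ref{thmA} gives
\[
\phi=\psi(x)\psi(1/x)\widehat P(x),
\]
where $P$ is the finite product of the factors $\Pi_\theta$ with $b=1$. Theorem \ref{thmBCD}, including uniqueness, follows once we show that \emph{every index that is not allowed has even multiplicity in $P$}.

For $p=2$ there is nothing to prove in type $D$. In type $C$ the degree of $P$ is even, and $\Pi_0$ is the only factor of odd degree, so the claim holds.

From now on $p$ is odd. In type $D$ the index $0$ is allowed, so we may multiply by $\widehat\Pi_0$ whenever convenient. Then Lemma \ref{lead} applies and gives $\widehat P\in\PP^G$. We may therefore assume that $\phi=\widehat P$.

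\subsection{Three lemmas}
\begin{lem}\label{split}
Let $P$ and $R$ be real palindromic polynomials such that $\widehat P\in\PP^G$ and $R(x^p)$ divides $P$. If $G=C$, assume that $\deg R$ is even. Then $\widehat P(x)=\phi'(x)\psi(x^p)$ for Laurent polynomials $\phi',\psi\in\PP^G$ with $R\mid\psi$.
\end{lem}
\begin{proof}
Expand $\prod_{i\le N}\widehat P(x_i)$ as in \eqref{steinberg} with $r=p$. By uniqueness of that expansion, each $Q_\lambda(z)$ is divisible by $\prod_i\widehat R(z_i)$. The function $\sum_\lambda\chi_\lambda(x)Q_\lambda(z)$ is positive for $G(N)\times G(N)$. It is the generating function of $N$ exchangeable pairs, which take values in a finite set independent of $N$.

Pass to a subsequential limit as $N\to\infty$. As in Proposition \ref{mult}, the limit is a mixture of positive products $\prod_i\Xi(x_i,z_i)$. Symmetry in the variables $x_i$ alone forces $\Xi=\phi'(x)\psi(z)$, with $\phi',\psi\in\PP^G$. Setting $z_i=x_i^p$ shows that $\phi'(x)\psi(x^p)=\widehat P$ almost surely.

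Let $\ell$ be a real linear functional vanishing on the multiples of $R$. Applying it in $z_1$ and in $z_2$ gives $\mathbb E\,\ell(\psi)^2=0$. So $R\mid\psi$ almost surely.
\end{proof}

\begin{lem}\label{tilt}
Let $P=\prod_{\beta\in B}(1+\beta x)$ be a product of polynomials $\Pi_\theta$, with $\widehat P\in\PP^G$. Let $\dim X=\deg P$. Put $H=Sp(X)$ if $G=C$. If $G=D$, assume that $\deg P$ is odd and put $H=SO(X)$. Then all tilting characters of $H$ are nonnegative at the torus point with spectrum $B$.
\end{lem}
\begin{proof}
By \eqref{howeid}, all $\ch M_\lambda(X)$ are nonnegative at this point. By the last part of Proposition \ref{howe}, the $M_\lambda(X)$ are the indecomposable summands of $(\bigwedge X)^{\otimes N}$; in type $D$ we use $O(X)=H\times\{\pm1\}$. The modules $\bigwedge^jX$ are tilting, and their highest weights generate the dominant weights of $H$. So every indecomposable tilting module occurs.
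\end{proof}

\begin{lem}\label{even}
Let $P$ be a palindromic polynomial with $P(0)=1$ and $\widehat P\in\PP^C$. Suppose that its restricted part $P_0$ is a product of restricted $\Pi_\theta$. Then $\deg P_0$ is even.
\end{lem}
\begin{proof}
Suppose not. Since $\deg P$ is even, the twisted part has odd degree. It equals $(1+z)R$ with $R$ palindromic of even degree. In Lemma \ref{split}, $\psi$ has even degree and divides the twisted part, so $\psi=\widehat R$. We may thus assume that $P=P_0(x)(1+x^p)$.

Take $X$ from Lemma \ref{tilt}, and let $V$ be the natural module of $SL(2)$. Apply Corollary \ref{constr} to $Sp(X)\times SL(2)$ and the orthogonal module $W=X\otimes V$, with $q=e^{\pi\ii/p^{m+1}}$ and $m$ large.

The Cauchy filtration \cite{ABW} of $\bigwedge^jW$ has factors $\nabla_\lambda(X)\otimes\Delta_{\lambda'}(V)$. The first tensor factor has a good filtration for $Sp(X)$ \cite{vdK}. The second becomes tilting after tensoring with $St_m$, for large $m$. So the self-dual module $\bigwedge^jW\otimes St_m$ has a good filtration and is tilting. Since $d(St_m)>0$, we get exactly
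\[
\phi_W(x)=P(qx)P(q^{-1}x),\qquad\widehat\phi_W\in\PP^D .
\]
For large $m$, the twisted part of $\phi_W$ is $R'=1+2z\cos\alpha+z^2$ with $\alpha=\pi/p^m$. By Lemma \ref{split}, $\widehat R'\in\PP^D$. But
\[
\prod_{i=1}^N(z_i+2\cos\alpha+z_i^{-1})=\ch{\textstyle\bigwedge^N}\Bbbk^{2N}+\sum_{j=1}^N2\cos(j\alpha)\,\ch{\textstyle\bigwedge^{N-j}}\Bbbk^{2N}.
\]
For odd $p$, the modules in the sum are distinct simple $SO(2N)$-modules, and the first term is a sum of two further simple modules. The coefficient with $j=p^m$ is negative, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmBCD}}
Let $P$ be a product of polynomials $\Pi_\theta$ with $\widehat P\in\PP^G$. Call an index \emph{forbidden} if it is not allowed.

\emph{Step 1.} By Lemmas \ref{even} and \ref{split}, both the restricted and the twisted part of $P$ give elements of $\PP^G$. The passage in \eqref{twist} changes the digit sum by the even number $p-1$. By induction on the degree, we may assume that all indices in $P$ are restricted. In type $D$ we also arrange that $\deg P$ is odd.

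\emph{Step 2.} Suppose that some forbidden index has odd multiplicity, and let $\theta$ be the largest such index. A factor with odd digit sum has even degree. So $\theta>0$: in type $C$ the degree of $P$ would otherwise be odd, and in type $D$ the index $0$ is allowed.

Put $\theta'=1-1/p-\theta$, which is restricted. Write all the indices with a common denominator $p^m$, and let $\theta=n/p^m$ and $\theta'=n'/p^m$. Since $n+n'=(p-1)p^{m-1}$, the number $n'$ is even in type $C$ and odd in type $D$.

Take $H$ and $X$ from Lemma \ref{tilt}. In both types, $W=X\otimes L(n')$ is a symplectic module for $H\times SL(2)$. Corollary \ref{constr}, with $q=e^{\pi\ii/p^m}$, gives
\[
\widehat\phi_W\in\PP^C,\qquad\phi_W\sim P\otimes B_{\theta'}.
\]
By Theorem \ref{one}(a), the restricted part of each $\Pi_\eta\otimes B_{\theta'}$ is a product of restricted factors $\Pi$. Let $e(\eta)$ be its degree, and let $m_\eta$ be the multiplicity of $\Pi_\eta$ in $P$. By Lemmas \ref{elem}(b) and \ref{even},
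\begin{equation}\label{parity}
\sum_\eta m_\eta e(\eta)\text{ is even.}
\end{equation}

\emph{Step 3.} We compute the terms of \eqref{parity}.
\begin{itemize}
\item If $\eta$ is allowed, then $e(\eta)$ is even. This is Lemma \ref{even} applied to the polynomial of the symplectic $SL(2)$-module $L(p^m\eta)\otimes L(n')$.
\item If $\eta<\theta$, then the multiset $B_\eta B_{\theta'}$ lies in the arc $|\arg\beta|<\pi(1-1/p)$ and contains no fibre. So $e(\eta)=\deg\Pi_\eta\deg\Pi_{\theta'}$.
\item If $\eta=\theta$, then $B_\theta B_{\theta'}$ lies in the closed arc and contains its endpoints once. The only fibre it can contain is the one through these endpoints. It does contain that fibre, because $L((p-1)p^{m-1})$ is a composition factor of $L(n)\otimes L(n')$. So $e(\theta)=\deg\Pi_\theta\deg\Pi_{\theta'}-p$.
\end{itemize}
Forbidden indices above $\theta$ have even multiplicity. Therefore
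\[
\sum_\eta m_\eta e(\eta)\equiv1+\deg\Pi_{\theta'}\sum_{\eta\text{ forbidden}}m_\eta\deg\Pi_\eta\pmod2 .
\]
In type $C$ the last sum is congruent to $\deg P$, which is even. In type $D$ the degree of $\Pi_{\theta'}$ is even. In both cases we contradict \eqref{parity}. \qed

\end{document}
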